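\documentclass[12pt]{amsart}

\newcommand{\rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\begin{document}

\title[The maximal angular velocity of a fluid body]{The maximal angular velocity of a self-gravitating fluid body}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Rigidly rotating bodies of self-gravitating fluid are considered in three dimensions.
The sharp bound $\omega^2\le 0.4493\ldots\,\pi G\rho_{\max}$ for the angular velocity is proved
for bodies of arbitrary shape and density distribution. It is attained only by a Maclaurin spheroid.
\end{abstract}

\maketitle

A body of fluid which turns rigidly about the $x_3$-axis with angular velocity $\omega>0$ is in
equilibrium under its own gravitation when its density and pressure satisfy
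\begin{equation}\label{equil}
\nabla p=\rho\,(G\nabla U+\omega^2x_\perp),\qquad U(x)=\int\frac{\rho(x')}{|x-x'|}\,dx',
\end{equation}
with $x_\perp=(x_1,x_2,0)$. We call $(\rho,p)$ a \emph{figure of equilibrium} if $\rho\ge0$ is a nonzero bounded
function with bounded support, $p\in L^1(\rr^3)$, and \eqref{equil} holds in the sense of distributions on all of $\rr^3$.
This includes the condition that the pressure vanish on the free surface.
The classical examples are the Maclaurin spheroids, which have constant density $\rho$ on a set
\begin{equation}\label{spheroid}
\{x: |x_\perp|^2+\beta^{-2}(x_3-z_0)^2<a^2\},
\end{equation}
with $0<\beta<1$, and angular velocity given by $\omega^2=\pi G\rho\, m(\beta)$, where
\begin{equation}\label{mac}
m(\beta)=\frac{2\beta(1+2\beta^2)\arccos\beta}{(1-\beta^2)^{3/2}}-\frac{6\beta^2}{1-\beta^2}.
\end{equation}
The maximum of $m$ is $m_*=0.4493\ldots$, taken at $\beta_*\approx0.368$, see \cite{chandra}.
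Theorem \ref{main}, which is the goal of this note, shows that every figure of equilibrium satisfies
$\omega^2\le m_*\pi G\|\rho\|_{L^\infty}$.
More precisely, no figure turns faster than the Maclaurin spheroid which has the same maximal density and the same
ratio of kinetic to potential energy. We assume no symmetry, convexity, connectedness or regularity, and no equation of state.

The problem of bounding the angular velocity goes back to Poincar\'e \cite{poincare}, who found that
$\omega^2<2\pi G\rho$ for a homogeneous figure with positive pressure. Crudeli \cite{crudeli} lowered the bound to $\pi G\rho$ for convex figures,
and Nikliborc \cite{nikliborc} removed the assumption of convexity. These results are discussed in \cite{licht}, and
versions for inhomogeneous bodies in \cite{tassoul}. There are many figures besides Maclaurin's, among them
the Jacobi ellipsoids, pear-shaped bodies, rings, and bodies with several components, see \cite{chandra,akm},
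and they have not been classified.
To our knowledge, the optimal constant has not been determined before, and no constant below $1$ was known, even for homogeneous figures.

Our first lemma resembles an argument of Sideris and Vega \cite{sv}. In order to prove the stability of circular vortex patches,
they write a combination of the moments of a planar set as the integral of a nonnegative weight over the region where the set differs from a disk.
In Lemma \ref{line} we use an identity of this kind on every line which meets the body.
The lines of a vertical plane are put together in Lemma \ref{plane}, which refines the inequality of \cite{sv} between area and moment of inertia,
and the vertical planes are put together in Lemma \ref{space}.
The symmetrization of the Cauchy kernel over triples of points in Lemma \ref{plane} is borrowed from Melnikov \cite{melnikov},
and the link with \eqref{equil} is the tensor virial theorem \cite{chandra}.
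Sharp bounds for the Newtonian field of a bounded density, with balls as extremals, are given in \cite{tkachev,wz}.
Ellipsoids are known to minimize anisotropic Coulomb energies with quadratic confinement when the kernel has a nonnegative Fourier transform \cite{mmrsv}.
That convexity is not available here, because the relevant kernel $(|y|^2-3y_3^2)/|y|^3$ has a Fourier transform which changes sign.

Our bound involves the maximal density, so for centrally condensed bodies it need not improve upon bounds which involve the mean density.
It says nothing about stability, and we have not been able to prove the corresponding statement for Roche's tidal problem.

By a \emph{normalized density} on $\rr^n$ we mean a measurable function with bounded support and values in $[0,1]$, which does not vanish
almost everywhere. Functions which agree almost everywhere are identified.

\begin{lemma}\label{line}
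Let $g$ be a normalized density on $\rr$ with mass $\ell$, and let $u(s)=\int\sgn(s-s')\,g(s')\,ds'$. Then
\[
\int u^2g\,ds=\frac{\ell^3}3\le\iint|s-s'|\,g(s)g(s')\,ds\,ds'.
\]
The two sides are equal exactly when $g$ is the indicator function of an interval.
\end{lemma}

\begin{proof}
Put $\Gamma(s)=\int_{-\infty}^sg$. Then $u=2\Gamma-\ell$ and $\Gamma'=g$, so that
\[
\int u^2g\,ds=\frac{\ell^3}3=2\int\Gamma(\ell-\Gamma)\,g\,ds.
\]
Writing $|s-s'|$ as the measure of the set of points between $s$ and $s'$, we see that the double integral equals $2\int\Gamma(\ell-\Gamma)\,ds$.
It therefore exceeds $\ell^3/3$ by
\[
2\int\Gamma(\ell-\Gamma)\,(1-g)\,ds\ge0.
\]
This vanishes precisely when $g=1$ on the interval $\{0<\Gamma<\ell\}$, outside of which $g=0$.
\end{proof}

For a normalized density $f$ on $\rr^2$, with points written $x=(s,z)$, define
\[
j=\int s^2f\,dx,\qquad
S(\eps)=\iint\frac{(s-s')^2f(x)f(x')}{(s-s')^2+\eps^2(z-z')^2}\,dx\,dx'.
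\]
The function $S$ is positive and continuous for $\eps\ge0$, it is smooth for $\eps>0$, and $S(0)=(\int f)^2$.

\begin{lemma}\label{plane}
For every normalized density on $\rr^2$ and every $\eps>0$,
\[
S'(\eps)\le-\frac{S(\eps)^2}{4\pi j}.
\]
\end{lemma}

\begin{proof}
For $\zeta\in\mathbb C$ with $\eta=\im\zeta>0$, let $\Lambda(x)=z-\zeta s$. This is a real linear isomorphism of $\rr^2$ onto $\mathbb C$. Set
\[
C(x)=\int\frac{f(x')\,dx'}{\Lambda(x)-\Lambda(x')},\qquad
F(\zeta)=\iint\frac{(s-s')f(x)f(x')}{\Lambda(x)-\Lambda(x')}\,dx\,dx'.
\]
The first integral converges absolutely and boundedly in $x$. The function $F$ is holomorphic in the upper half plane, and
$F=2\int sCf\,dx$, by antisymmetry. We claim that
\begin{equation}\label{disk}
|F(\zeta)|^2\le4\pi j\,\im F(\zeta).
\end{equation}

Substitute $x'=x-\sigma(1,v)$, so that $dx'=|\sigma|\,d\sigma\,dv$ and $\Lambda(x)-\Lambda(x')=\sigma(v-\zeta)$. We obtain
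\[
\im C(x)=\int\frac{\eta\,u(x,v)}{|v-\zeta|^2}\,dv,\qquad
\im F(\zeta)=\int\frac{\eta\,\gamma(v)}{|v-\zeta|^2}\,dv>0,
\]
where
\begin{align*}
u(x,v)&=\int\sgn(\sigma)\,f(x-\sigma(1,v))\,d\sigma,\\
\gamma(v)&=\iint|\sigma|\,f(x)f(x-\sigma(1,v))\,d\sigma\,dx.
\end{align*}
Apply Lemma \ref{line} to $g(s)=f(s,b+vs)$ and integrate in $b$. This gives $\int u(x,v)^2f(x)\,dx\le\gamma(v)$ for every $v$.
Since $\int\eta|v-\zeta|^{-2}dv=\pi$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{imag}
\int(\im C)^2f\,dx\le\pi\im F(\zeta).
\end{equation}

For distinct complex numbers $a,b,c$,
\[
\frac1{(a-b)(a-c)}+\frac1{(b-c)(b-a)}+\frac1{(c-a)(c-b)}=0.
\]
Writing $\int C^2f\,dx$ as a triple integral and permuting the variables, we find that $\int C^2f\,dx=0$.
Hence $\int(\re e^{i\alpha}C)^2f\,dx$ does not depend on $\alpha\in\rr$, and it equals the left side of \eqref{imag}.
Choosing $\alpha$ so that $e^{i\alpha}F=|F|$, we get
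\[
|F|^2=4\left(\int s\,\re(e^{i\alpha}C)\,f\,dx\right)^2\le4j\int(\im C)^2f\,dx,
\]
and \eqref{disk} follows.

The set $\{w:|w|^2\le4\pi j\im w\}$ is a disk, symmetric under $w\mapsto-\bar w$. So the holomorphic function
\[
\tilde F(\zeta)=\tfrac12\left(F(\zeta)-\overline{F(-\bar\zeta)}\right)
\]
also satisfies \eqref{disk}, and $\im\tilde F>0$. It follows that
\[
H(\zeta)=\im\left(-\frac1{\tilde F(\zeta)}\right)-\frac1{4\pi j}
\]
is harmonic and nonnegative in the upper half plane. By the Herglotz representation \cite[Chapter 7]{abr}, there are a number $c_0\ge0$
and a measure $\nu\ge0$ on $\rr$ such that
\[
H(\zeta)=c_0\eta+\int\frac{\eta\,d\nu(v)}{|v-\zeta|^2}.
\]
In particular, $H(i\eta)/\eta$ is nonincreasing in $\eta$. For $\eta=1/\eps$ we have $\tilde F(i\eta)=i\im F(i\eta)=i\eps S(\eps)$, and therefore
\[
\frac{H(i\eta)}\eta=\frac1{S(\eps)}-\frac\eps{4\pi j}.
\]
The right side is thus nondecreasing in $\eps$, which is the assertion.
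\end{proof}

To compare with \cite{sv}, let $f$ be the indicator function of a set $A$, and let $\tilde j=\int_Az^2dx$.
Lemma \ref{plane} gives $1/S(1)\ge|A|^{-2}+(4\pi j)^{-1}$. Exchanging $s$ and $z$ replaces $S(1)$ by $|A|^2-S(1)$, and the two inequalities
together imply that $|A|^2\le4\pi(j\tilde j)^{1/2}\le2\pi\int_A|x|^2dx$. With the origin at the center of mass, this is the inequality of \cite[Lemma 1]{sv}.

The case of equality in Lemma \ref{plane} corresponds to the functions
\[
k_\beta(\eps)=\frac\beta{1+\beta\eps},\qquad k_\beta'=-k_\beta^2.
\]

\begin{lemma}\label{ellipse}
Let $\beta>0$. A normalized density $f$ on $\rr^2$ satisfies $S=4\pi j\,k_\beta$ on $[0,1]$ if and only if it is the indicator function of an ellipse
\[
\{(s,z):s^2+\beta^{-2}(z-z_0)^2<R^2\}.
\]
\end{lemma}

\begin{proof}
For such an ellipse, $j=\pi\beta R^4/4$. Map it to a disk by rescaling $z$. The direction $\theta$ of the difference of two points of a disk is uniformly distributed, so
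\[
S(\eps)=\frac{(\pi\beta R^2)^2}{2\pi}\int_0^{2\pi}\frac{\cos^2\theta\,d\theta}{\cos^2\theta+\beta^2\eps^2\sin^2\theta}
=\frac{\pi^2\beta^2R^4}{1+\beta\eps}=4\pi j\,k_\beta(\eps).
\]

Conversely, assume that $S=4\pi jk_\beta$ on $[0,1]$. Let $E$ be the ellipse as above with $z_0=0$ and area $\int f$.
Since $(\int f)^2=S(0)=4\pi j\beta$, the ellipse has the same value of $j$ as $f$, and hence the same function $S$ on $[0,1]$.
Let $h(s)=\int f(s,z)\,dz$, and let $h_E(s)=2\beta(R^2-s^2)_+^{1/2}$ be the corresponding function for $E$.

The function $K(y)=\int f(x)f(x-y)\,dx$ is continuous with compact support. Therefore, as $\eps\to0$,
\[
\frac{S(0)-S(\eps)}\eps=\int\frac{\eps y_2^2}{y_1^2+\eps^2y_2^2}\,K(y)\,dy\longrightarrow\pi\int|y_2|\,K(0,y_2)\,dy_2.
\]
By assumption, the limit is $4\pi j\beta^2$. Using Lemma \ref{line} on vertical lines, we obtain
\begin{equation}\label{cubes}
\frac13\int h^3ds\le\int|y_2|\,K(0,y_2)\,dy_2=4\beta^2j=\frac13\int h_E^3\,ds.
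\end{equation}
On the other hand, for each $s$ the function $t\mapsto t^3/3+4\beta^2(s^2-R^2)t$ has a unique minimum on $[0,\infty)$, at $t=h_E(s)$.
Since $h$ and $h_E$ have the same mass and the same second moment, integration in $s$ shows that $\int h^3\ge\int h_E^3$, with equality only for $h=h_E$.
Thus $h=h_E$, and equality holds in \eqref{cubes}. By Lemma \ref{line}, for almost every $|s|<R$ the function $f(s,\cdot)$ is the indicator function of an interval of
length $h_E(s)$, with some center $c(s)$.

For $s\ne s'$, the kernel of $S(1)$ is a strictly decreasing function of $|z-z'|$. Its integral over a product of two intervals of given positive lengths
is therefore largest when, and only when, the intervals have the same center. Since $f$ and $E$ have the same value of $S(1)$, we conclude that $c(s)=c(s')$ for almost every pair $s,s'\in(-R,R)$.
So $c$ is constant.
\end{proof}

We now pass to three dimensions. For a bounded function $f\ge0$ with bounded support in $\rr^3$, and with $y=x-x'$, let
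\begin{gather*}
I(f)=\int|x_\perp|^2f\,dx,\qquad V(f)=\iint\frac{f(x)f(x')}{|y|}\,dx\,dx',\\
V_3(f)=\iint\frac{y_3^2}{|y|^3}\,f(x)f(x')\,dx\,dx'.
\end{gather*}
With $\mu(\eps)=\frac2\pi(1-\eps^2)^{-1/2}$, define for $0<\beta\le1$
\[
v(\beta)=\int_0^1k_\beta\,\mu\,d\eps,\qquad v_3(\beta)=-\int_0^1\eps k_\beta'\,\mu\,d\eps,\qquad
\lambda(\beta)=\frac{v_3'(\beta)}{v'(\beta)}.
\]
Writing $q(\eps)=(1+\beta\eps)^{-2}$, we have
\begin{equation}\label{derivs}
\begin{aligned}
v&=\beta\int_0^1(1+\beta\eps)\,q\mu\,d\eps,&\qquad v_3&=\beta\int_0^1\beta\eps\, q\mu\,d\eps,\\
v'&=\int_0^1q\mu\,d\eps,& v_3'&=\int_0^1\frac{2\beta\eps}{1+\beta\eps}\,q\mu\,d\eps=-\int_0^1\eps q'\mu\,d\eps.
\end{aligned}
\end{equation}
Since $\beta\eps<2\beta\eps/(1+\beta\eps)<1$ for $0<\eps<1$, these formulas show that
\begin{equation}\label{order}
0<\frac{v_3(\beta)}{v(\beta)}<\lambda(\beta)<1.
\end{equation}

\begin{lemma}\label{space}
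Let $0<\beta\le1$ and $\lambda=\lambda(\beta)$. Every normalized density $f$ on $\rr^3$ satisfies
\[
\lambda V(f)-V_3(f)\le2\pi^2I(f)\,\big(\lambda v(\beta)-v_3(\beta)\big).
\]
The two sides are equal exactly when $f$ is the indicator function of a spheroid \eqref{spheroid} with this value of $\beta$. In that case
$V=2\pi^2Iv(\beta)$ and $V_3=2\pi^2Iv_3(\beta)$.
\end{lemma}

\begin{proof}
Introduce the function
\[
\cS(\eps)=\iint\frac{|y_\perp|}{|y_\perp|^2+\eps^2y_3^2}\,f(x)f(x')\,dx\,dx'.
\]
It is continuous on $[0,1]$ and $C^1$ on $(0,1]$, because $1/|y_\perp|$ is locally integrable in $\rr^3$. We have the elementary formula
\[
\frac1{|y|}=\int_0^1\frac{|y_\perp|}{|y_\perp|^2+\eps^2y_3^2}\,\mu(\eps)\,d\eps.
\]
The operator $-y_3\partial_{y_3}$ turns the left side into $y_3^2/|y|^3$, and it acts on the fraction as $-\eps\partial_\eps$. Hence
\begin{equation}\label{repr}
V=\int_0^1\cS\,\mu\,d\eps,\qquad V_3=-\int_0^1\eps\,\cS'\mu\,d\eps.
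\end{equation}

For $\varphi\in[0,\pi)$ and $t\in\rr$, let $e=(\cos\varphi,\sin\varphi,0)$ and $e^\perp=(-\sin\varphi,\cos\varphi,0)$, and consider the vertical section
\[
f_{\varphi,t}(s,z)=f(se+te^\perp+ze_3).
\]
Let $S_{\varphi,t}$ and $j_{\varphi,t}$ be its planar quantities. Two distinct horizontal points $x_\perp$, $x_\perp'$ can be written uniquely as $se+te^\perp$, $s'e+te^\perp$, and
\begin{equation}\label{pairs}
dx_\perp\,dx_\perp'=|s-s'|\,ds\,ds'\,dt\,d\varphi.
\end{equation}
Using this and $\int_0^\pi(x\cdot e)^2d\varphi=\frac\pi2|x_\perp|^2$, we find that
\begin{equation}\label{slices}
\cS(\eps)=\iint S_{\varphi,t}(\eps)\,dt\,d\varphi,\qquad 2\pi^2I=\iint4\pi j_{\varphi,t}\,dt\,d\varphi.
\end{equation}
Every section of the spheroid \eqref{spheroid} is either empty or an ellipse as in Lemma \ref{ellipse}. So for the spheroid $\cS=2\pi^2Ik_\beta$,
and \eqref{repr} gives the stated values of $V$ and $V_3$.

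For general $f$, put $P_{\varphi,t}=(S_{\varphi,t}-4\pi j_{\varphi,t}k_\beta)/q$. If the section does not vanish, then Lemma \ref{plane} gives, with the subscripts omitted,
\begin{equation}\label{mono}
qP_{\varphi,t}'=S'+2k_\beta S-4\pi jk_\beta^2\le-\frac{(S-4\pi jk_\beta)^2}{4\pi j}\le0.
\end{equation}
By \eqref{slices}, the function
\[
P=\frac{\cS-2\pi^2Ik_\beta}q=\iint P_{\varphi,t}\,dt\,d\varphi
\]
is nonincreasing on $[0,1]$. Being continuous on $[0,1]$ and $C^1$ on $(0,1]$, it is also absolutely continuous.

Let $D$ denote the right side of the desired inequality minus the left side. By \eqref{repr},
\[
D=-\int_0^1\big(\eps(qP)'+\lambda qP\big)\mu\,d\eps=-\int_0^1\big(\eps q\mu\,P'+n'P\big)\,d\eps,
\]
where
\[
n(\eps)=\int_0^\eps\big(rq'(r)+\lambda q(r)\big)\mu(r)\,dr.
\]
We have $n(0)=0$, and \eqref{derivs} shows that $n(1)=\lambda v'-v_3'=0$. An integration by parts now gives
\begin{equation}\label{defect}
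D=\int_0^1(-P')\,w\,d\eps,\qquad w=\eps q\mu-n.
\end{equation}
Since $(\eps\mu)'=\mu/(1-\eps^2)$ and $\lambda<1$,
\[
w(0)=0\quad\mbox{and}\quad w'=\left(\frac1{1-\eps^2}-\lambda\right)q\mu>0.
\]
Thus $w>0$ on $(0,1)$, and $D\ge0$.

Suppose that $D=0$. Then $P(0)=P(1)$, by \eqref{defect}, so $P_{\varphi,t}$ is constant on $[0,1]$ for almost every $(\varphi,t)$.
By \eqref{mono} and Lemma \ref{ellipse}, almost every section is either zero or the indicator function of an ellipse
$\{s^2+\beta^{-2}(z-z_0)^2<R^2\}$, where $z_0$ and $R$ may depend on the section.
In particular, almost every vertical line carries either no mass or an interval on which $f=1$.
Let $h(x_\perp)$ be the mass on the line, and where $h>0$ let $c(x_\perp)$ be the center of the interval. Along almost every horizontal line, the functions
\[
c\quad\mbox{and}\quad\frac{h^2}{4\beta^2}+|x_\perp|^2
\]
are constant on $\{h>0\}$, with the values $z_0$ and $R^2+t^2$. By \eqref{pairs}, each of them takes the same value at almost every pair of points of $\{h>0\}$.
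Hence $z_0$ and $a^2=R^2+t^2$ are the same for almost all nonzero sections. Along such a section, $h>0$ on the whole chord of the disk $\{|x_\perp|<a\}$.
Using \eqref{pairs} again, we see that $h(x_\perp')>0$ for almost every pair of points such that $h(x_\perp)>0$ and $|x_\perp'|<a$.
Therefore $\{h>0\}$ is this disk, and $f$ is the indicator function of \eqref{spheroid}.
\end{proof}

The kinetic and potential energies of a figure of equilibrium are
\[
T=\tfrac12\omega^2I(\rho)\quad\mbox{and}\quad W=-\tfrac12G\,V(\rho).
\]

\begin{theorem}\label{main}
Let $(\rho,p)$ be a figure of equilibrium with angular velocity $\omega>0$, and let $\rho_{\max}=\|\rho\|_{L^\infty}$.
There is a unique $\beta\in(0,1)$ for which the Maclaurin spheroid has the same ratio $T/|W|$, and
\[
\omega^2\le m(\beta)\,\pi G\rho_{\max}\le m_*\,\pi G\rho_{\max}.
\]
The first inequality is strict unless the figure is a Maclaurin spheroid. The value $m_*\pi G\rho_{\max}$ is attained only by the Maclaurin spheroids with axis ratio $\beta_*$.
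\end{theorem}

\begin{proof}
Outside a large ball, $p$ is constant and integrable, hence zero. We may therefore test the $l$-th component of \eqref{equil} against $x_l$. By symmetrization,
\[
\int\rho\,x_l\,\partial_lU\,dx=-\frac12\iint\frac{y_l^2}{|y|^3}\,\rho(x)\rho(x')\,dx\,dx'.
\]
The third component, and the sum of the first two, give
\[
\int p\,dx=\frac G2V_3,\qquad 2\int p\,dx+\omega^2I=\frac G2(V-V_3).
\]
Eliminating the pressure, we obtain
\begin{equation}\label{virial}
2T=\omega^2I(\rho)=\frac G2\big(V(\rho)-3V_3(\rho)\big),\qquad \frac T{|W|}=\frac12\left(1-\frac{3V_3}V\right).
\end{equation}
In particular, $0<V_3/V<1/3$.

By \eqref{order}, the function $\kappa=v_3/v$ satisfies $\kappa'=(\lambda-\kappa)v'/v>0$. Moreover $\kappa(\beta)\le\beta$, by \eqref{derivs}, and $\kappa(1)=1/3$, since $V_3=V/3$ for a ball.
So there is exactly one $\beta\in(0,1)$ with $\kappa(\beta)=V_3/V$. According to \eqref{virial} and the last statement of Lemma \ref{space},
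this is the Maclaurin spheroid with the same ratio $T/|W|$. Applied to that spheroid, the same two facts give
\begin{equation}\label{mv}
m(\beta)=\pi\big(v(\beta)-3v_3(\beta)\big).
\end{equation}
One can also check \eqref{mv} directly against \eqref{mac}, using $v=\frac2\pi\beta(1-\beta^2)^{-1/2}\arccos\beta$ and $v_3=v-\beta v'$.

Now apply Lemma \ref{space} to $f=\rho/\rho_{\max}$, with this value of $\beta$. It states that
\[
(\lambda-\kappa)\,V(f)\le2\pi^2I(f)\,(\lambda-\kappa)\,v(\beta),
\]
and $\lambda-\kappa>0$, by \eqref{order}. Hence, by \eqref{virial} and \eqref{mv},
\[
\omega^2=G\rho_{\max}\,(1-3\kappa)\,\frac{V(f)}{2I(f)}\le\pi^2G\rho_{\max}\,(1-3\kappa)\,v(\beta)=m(\beta)\,\pi G\rho_{\max}.
\]
If equality holds, then $f$ is the indicator function of a spheroid \eqref{spheroid}, so the figure is a Maclaurin spheroid.

It remains to see that $m$ has only one maximum point. It is positive on $(0,1)$ and tends to zero at both ends.
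At any maximum point $\beta_1$, \eqref{mv} gives $\lambda(\beta_1)=1/3$, and Lemma \ref{space} becomes
\[
V(f)-3V_3(f)\le2\pi m_*\,I(f),
\]
with equality only for spheroids of axis ratio $\beta_1$. A spheroid whose axis ratio is any maximum point of $m$ gives equality, so the maximum point is unique.
\end{proof}

The equation \eqref{equil} was used only through \eqref{virial}, so the bound is not limited to rigid rotation.
Suppose that the body is steady in the rotating frame and has there a horizontal velocity $u$, with $\rho|u|^2\in L^1$.
Then $\nabla\cdot(\rho u\otimes u)+2\omega\rho\,e_3\times u$ is added to the left side of \eqref{equil}.
The same test functions give $2T=\frac G2(V-3V_3)$, where now $T=\frac12\int\rho\,|u+\omega e_3\times x|^2dx$.
The last display of the proof then shows that
\[
\frac{2T}{I(\rho)}\le m_*\,\pi G\rho_{\max}.
\]
For a differentially rotating star, the left side is the mean square of the angular velocity with respect to the measure $\rho|x_\perp|^2dx$.

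\end{document}
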